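# Sheaves on deleted joins and the crossing number of complete complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Harary–Hill and Zarankiewicz conjectures on crossing numbers of graphs were proved in 2026. Their analogues for $d$-dimensional complexes drawn in $\mathbb R^{2d}$, studied by Hubard, Ndiaye and Solé-Pi, have remained open. We settle both, exactly and in every dimension. The complete $d$-dimensional complex on $n$ vertices has crossing number
$$\binom{\lfloor n/2\rfloor}{d+1}\binom{\lfloor (n-1)/2\rfloor}{d+1},$$
and the complete $(d+1)$-partite complex with parts of sizes $n_1,\dots,n_{d+1}$ has crossing number $\prod_s\lfloor n_s/2\rfloor\lfloor (n_s-1)/2\rfloor$. The lower bounds hold for all continuous maps, even if one counts only intersecting pairs of vertex-disjoint faces.

Our tool is an integer invariant of subcomplexes of a deleted join, which we call the *capacity*. Removing a top-dimensional face lowers it by at most one, and a Borsuk–Ulam theorem holds as long as it is positive.

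## 1 Introduction

The van Kampen–Flores theorem provides $d$-dimensional complexes that cannot be drawn in $\mathbb R^{2d}$ without a crossing. This paper determines how many crossings are needed for the two basic families of such complexes.

Let $\Delta$ be a finite simplicial complex of dimension $d\ge1$. Its *crossing number* $\operatorname{cr}(\Delta)$ is the least number of double points of a generic piecewise linear map from $\Delta$ to $\mathbb R^{2d}$, or equivalently to $S^{2d}$. Restricting to drawings by geodesic simplices in $S^{2d}$ gives $\operatorname{cr}_S(\Delta)$. Finally, $\operatorname{cr}_\iota(\Delta)$ is the minimum, over all continuous maps to $\mathbb R^{2d}$, of the number of unordered pairs of vertex-disjoint $d$-faces whose images meet. Thus
$$\operatorname{cr}_\iota(\Delta)\le \operatorname{cr}(\Delta)\le \operatorname{cr}_S(\Delta).$$
Throughout, $k=d+1$ and $(m)_k=m(m-1)\cdots(m-k+1)$.

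### 1.1 Complete Complexes

Let $K_n^d$ be the $d$-skeleton of the simplex with $n$ vertices, and put
$$H_d(n)=\binom{\lfloor n/2\rfloor}{d+1}\binom{\lfloor (n-1)/2\rfloor}{d+1}.$$

The equality $\operatorname{cr}(K_n^1)=H_1(n)$ is the Harary–Hill conjecture. Streltsova and Wagner [15] proved it for geodesic drawings in $S^2$, and OpenAI [10] proved it in general by the polynomial method; see also [2, 13]. Schaefer and Štefankovič [14] extended the result to the independent odd crossing number.

Hubard, Ndiaye and Solé-Pi [5] proposed a generalization of the conjecture to all $d$. They showed that $\operatorname{cr}_S(K_n^d)\le H_d(n)$, and that equality here would follow from the Eckhoff–Linhart–Welzl conjecture. Their unconditional lower bound, $\binom n{2d+2}/(2d+3)$ for $n\ge 2d+3$, comes from double counting. For large $n$ it is smaller than $H_d(n)$ by a factor of order $\sqrt d$. Our main result closes this gap.

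**Theorem 1.** For all $n,d\ge1$,
$$\operatorname{cr}_\iota(K_n^d)=\operatorname{cr}(K_n^d)=\operatorname{cr}_S(K_n^d)=H_d(n).$$

The proof does not use the planar case, so it also gives a new proof for $d=1$.

### 1.2 Complete Multipartite Complexes

Zarankiewicz's conjecture on complete bipartite graphs was proved in [11]. For the join of $d+1$ sets of equal size, the asymptotic upper and lower bounds in [5] differ by the factor $(3/2)^{d+1}$.

**Theorem 2.** For $\Delta=[n_1]*\dots*[n_{d+1}]$,
$$\operatorname{cr}_\iota(\Delta)=\operatorname{cr}(\Delta)=\operatorname{cr}_S(\Delta)=\prod_{s=1}^{d+1}\Big\lfloor\frac{n_s}2\Big\rfloor\Big\lfloor\frac{n_s-1}2\Big\rfloor .$$

### 1.3 The Capacity

Let $G_n$ be the bipartite graph with vertices $x_1,\dots,x_n,y_1,\dots,y_n$ and edges $x_iy_j$ for $i\ne j$. We regard it as a simplicial complex, with the empty face included. Put
$$\Sigma=G_{n_1}*\dots*G_{n_k}.$$
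A face of $\Sigma$ is a list $(u_1,v_1,\dots,u_k,v_k)$ in which entries may be missing. Here $u_s$ and $v_s$ are the indices of its $x$-vertex and its $y$-vertex in the $s$-th factor, so $u_s\ne v_s$. A *top face* has all $2k$ entries. The involution $T$ exchanges $u_s$ and $v_s$ for all $s$.

**Theorem 3.** Fix positive integers $a_s,b_s$ with $a_s+b_s=n_s-1$. Every subcomplex $X\subseteq\Sigma$ can be assigned an integer $h(X)\ge0$, its *capacity*, with the following properties.

1. Removing a top face from $X$ lowers $h(X)$ by at most $1$.
2. If $h(X)>0$, there is no equivariant map from $X\cap TX$ to $S^{2k-2}$ with the antipodal action.
3. $h(\Sigma)=\prod_s a_sb_s$.
4. Suppose that all $n_s$ equal $n=p+q+1$, where $p,q\ge k$, and that
$$a_s=p+k+1-2s,\qquad b_s=q-k-1+2s.$$
Let $\Lambda$ be the *staircase complex*, consisting of the faces with $u_s\ne v_t$ whenever $s<t$ and both entries are present. Then $h(\Lambda)=(p)_k(q)_k$.

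The capacity is the length of a zeroth cohomology object, taken for a t-structure that we build one join factor at a time.

**Remark 4.** Each step follows the two-stage tilting construction of Bridgeland [3] and Arcara and Bertram [1] for algebraic surfaces. Lemma 7 takes the place of the Bogomolov inequality. Adding one factor at a time is in the spirit of Liu [6]. To our knowledge, a related inequality for intersections of vector subspaces is part of the proof in [11]. The use of deleted joins is classical [8], and the chain argument at the end of Section 5 is the standard homological proof of the Borsuk–Ulam theorem; see [17].

## 2 Bounding the Crossing Numbers

*Proof of the lower bounds in Theorems 1 and 2.* Let $\Delta$ be either complex. We may assume that the claimed value is positive. Let $f:\Delta\to\mathbb R^{2d}$ be continuous, with $N$ intersecting pairs of disjoint $d$-faces. A small perturbation creates no new intersecting pair. By general position, we may therefore assume that disjoint faces whose dimensions sum to less than $2d$ have disjoint images. Choose an order $(\sigma,\tau)$ for each intersecting pair.

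For Theorem 2, take $a_s=\lfloor n_s/2\rfloor$ and $b_s=\lfloor(n_s-1)/2\rfloor$. Each $(\sigma,\tau)$ is a top face of $\Sigma$. Removing these faces leaves a complex $X$ with $h(X)\ge\prod a_sb_s-N$.

For Theorem 1, use Theorem 3(4) with $p=\lfloor n/2\rfloor$ and $q=\lfloor (n-1)/2\rfloor$. For each $(\sigma,\tau)$, remove from $\Lambda$ the $(k!)^2$ top faces with $\{u_1,\dots,u_k\}=\sigma$ and $\{v_1,\dots,v_k\}=\tau$. This leaves a complex $X$ with $h(X)\ge (k!)^2(H_d(n)-N)$.

In both cases, the $u$-entries and the $v$-entries of any face of $X\cap TX$ span disjoint faces of $\Delta$ with disjoint images. A point of $X\cap TX$ thus determines a formal combination $t\xi+(1-t)\zeta$ of points in two such faces. Send it to
$$t\,(1,f(\xi))-(1-t)\,(1,f(\zeta))\in\mathbb R^{2k-1}.$$
This map is continuous, equivariant and nowhere zero. Theorem 3(2) gives $h(X)=0$, which is the required bound. ∎

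*Proof of the upper bounds.* We place the vertices at vectors in $\mathbb R^{2k-1}$ and project radially to $S^{2d}$. In both constructions, two $d$-faces that share a vertex have linearly independent vertices. Two disjoint $d$-faces support a unique linear dependency up to scale, and it has no zero coefficient. They cross, exactly once, if and only if its signs separate the two faces. A small perturbation removes triple points.

For $K_n^d$ we use the cocyclic vectors $(-1)^i(1,i,\dots,i^{2d})$, as in [16, 15] for $d=1$ and in [5] for all $d$. The dependency on $i_1<\dots<i_{2k}$ has signs $(-1)^{i_s-s}$. The numbers $i_s-s$ form an arbitrary multiset of size $2k$ from $\{0,\dots,n-2k\}$. Exactly $H_d(n)$ such multisets have $k$ even and $k$ odd elements.

For the join, write $\mathbb R^{2k}$ as a sum of $k$ planes, and fix a nonzero vector $z_s$ in the $s$-th plane. Place the $s$-th part at pairwise nonparallel vectors in that plane, split as evenly as possible between the two open sides of $\mathbb Rz_s$. Now pass to the quotient by $z_1+\dots+z_k$. A choice of two vertices from each part gives a crossing precisely when, for every $s$, the two lie on the same side of $\mathbb Rz_s$. In the $s$-th part there are $\lfloor n_s/2\rfloor\lfloor(n_s-1)/2\rfloor$ such pairs. ∎

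**Remark 5.** Let $\mu$ be a probability measure on $S^{2d}$ that vanishes on great hyperspheres. Apply Theorem 1 to $n$ independent samples and let $n\to\infty$. It follows that the dependency among $2d+2$ samples has $d+1$ coefficients of each sign with probability at least $\binom{2d+2}{d+1}/4^{d+1}$. By Wendel's argument [18], centrally symmetric measures attain this value.

## 3 Slopes and an Inequality for Subobjects

In this section and the next, fix positive integers $a,b$ with $a+b=n-1$. Let $\Pi$ be the poset of faces of $G_n$, with arrows from faces to their subfaces. Let $\mathcal A$ be an abelian category with an additive integer function $\ell$ that is positive on nonzero objects. In particular, $\mathcal A$ has finite length.

A *sheaf* is a functor $K:\Pi\to\mathcal A$. We denote its components at $\varnothing,x_i,y_j,x_iy_j$ by $E,L_i,R_j,U_{ij}$. Put
$$e=\ell(E),\quad \lambda=\sum_i\ell(L_i),\quad \rho=\sum_j\ell(R_j),\quad \eta=\sum_{i\ne j}\ell(U_{ij}),$$
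and define two additive functions
$$\deg K=\lambda+\rho-ne,\qquad \chi(K)=\eta-a\lambda-b\rho+ab\,e. \tag{1}$$

A *point sheaf* is a sheaf supported on edges. A sheaf is *torsion-free* if all its maps are injective, so that $L_i,R_j\subseteq E$ and $U_{ij}\subseteq L_i\cap R_j$.

For torsion-free $K$ and $V\subseteq E$, let $K|V$ be the subsheaf obtained by intersecting all components with $V$. The quotient by it is torsion-free, and we denote it by $K/V$. Write
$$\rho(V)=\sum_j\ell(V\cap R_j),\qquad \rho_i(V)=\sum_{j\ne i}\ell(V\cap R_j).$$
Then $\eta\le\sum_i\rho_i(L_i)$.

**Lemma 6.** Let $K$ be torsion-free. Suppose that $\rho(V)\le(a+1)\ell(V)$ and $\rho(E)-\rho(V)\ge a\,\ell(E/V)$ for all $V\subseteq E$. Then $\chi(K)\le0$.

*Proof.* Put $\varphi=\rho(E)-ae$, so that $0\le\varphi\le e$, and put
$$\varphi_i=\max_V\big(\rho_i(V)-a\ell(V)\big).$$
Since $\chi(K)\le\sum_i\varphi_i-b\varphi$, it suffices to prove $\sum_i\varphi_i\le b\varphi$. We use induction on $e$.

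Suppose first that some $\varphi_i$ is attained at a subobject $V\ne0,E$. We claim that $K|V$ and $K/V$ satisfy the hypotheses. The first hypothesis passes to $K|V$, and the second passes to $K/V$. For $W\subseteq V$, the choice of $V$ gives
$$\rho(V)-\rho(W)\ge\rho_i(V)-\rho_i(W)\ge a\,\ell(V/W).$$
For $W\supseteq V$, it gives
$$\rho(W)-\rho(V)\le\rho_i(W)-\rho_i(V)+\ell(W/V)\le(a+1)\ell(W/V).$$
This proves the claim. With respect to $K|V$ and $K/V$, the number $\varphi$ is additive and every $\varphi_j$ is subadditive. So induction applies.

Otherwise $\varphi_i=\max(0,\varphi-\ell(R_i))$ for all $i$. Let $I=\{i:\varphi_i>0\}$ and $t=|I|$. If $t\le b$, we are done. If $t\ge b+1$, then
$$\sum_{i\in I}\ell(R_i)\ge ae+\varphi-(n-t)e=\varphi+(t-b-1)e\ge(t-b)\varphi,$$
and again $\sum_i\varphi_i\le b\varphi$. ∎

Let $\mathcal F$ be the class of torsion-free sheaves all of whose subsheaves have degree at most $0$.

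**Lemma 7.** Let $K\in\mathcal F$ and $c\ge0$. If $\deg(K/V)+\ell(E/V)\ge-c$ for all $V\subseteq E$, then $\chi(K)\le ac$. In particular, every $K\in\mathcal F$ satisfies
$$\chi(K)\le-a\deg K. \tag{2}$$

*Proof.* We use a Harder–Narasimhan filtration $0=E_0\subset\dots\subset E_m=E$. That is, we choose $E_t/E_{t-1}$ to maximize the slope $\rho/\ell$ among the nonzero subobjects of $E/E_{t-1}$, with $\rho$ computed in $K/E_{t-1}$. The slopes satisfy $\mu_1\ge\dots\ge\mu_m\ge0$.

Let $K_t$ be the successive quotient sheaves, and put $\delta_t=\lambda(K_t)-b\,e(K_t)$. Since $\eta(K_t)\le\mu_t\lambda(K_t)$, we have
$$\chi(K_t)\le(\mu_t-a)\delta_t.$$
We split the sum $\chi(K)=\sum_t\chi(K_t)$ into three ranges.

If $\mu_t>a+1$, then $\deg(K|E_t)\le0$ gives
$$\delta_1+\dots+\delta_t\le(n-b)\ell(E_t)-\rho(E_t)\le0.$$
In this range the weights $\mu_t-a$ are positive and nonincreasing. By summation by parts, the range contributes at most $0$.

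If $a\le\mu_t\le a+1$, then $\chi(K_t)\le0$ by Lemma 6.

If $\mu_t<a$, then $K'=K/E_{t-1}$ satisfies $\rho(K')\le a\,e(K')$. Hence
$$\delta_t+\dots+\delta_m=\lambda(K')-b\,e(K')\ge\deg K'+e(K')\ge-c.$$
In this range the weights $a-\mu_t$ are nondecreasing and lie in $(0,a]$. By summation by parts, the range contributes at most $ac$.

For (2), note that $\deg(K/V)\ge\deg K$ and take $c=-\deg K$. ∎

## 4 Tilting and Measured Categories

We work with stable ∞-categories [7, Ch. 1], so that cones are functorial. All t-structures are indexed cohomologically. We use two standard facts.

- **Tilting** ([4]; see [12, §1.1]). Let $(\mathcal T,\mathcal F)$ be a torsion pair in the heart of a bounded t-structure. The objects with $H^{-1}\in\mathcal F$, $H^0\in\mathcal T$ and no other cohomology form the heart of a new bounded t-structure. An object of the old heart has new cohomology only in degrees $0$ and $1$, given by its torsion part and its shifted torsion-free part.
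- **Verdier quotients** ([9, Thm. I.3.3]). The quotient by a thick subcategory is stable, and it is universal among exact functors killing that subcategory. Every morphism in it is represented by a roof $X\leftarrow X'\to Y$ whose left arrow has its cone in the subcategory.

**Definition 8.** A *measured category* is a stable category $\mathcal D$ equipped with

- a bounded t-structure, with heart $\mathcal A$;
- a homomorphism $\ell:K_0(\mathcal D)\to\mathbb Z$, the *length*, that is positive on nonzero objects of $\mathcal A$;
- an exact anti-equivalence $D$, with $D^2\simeq\mathrm{id}$, that preserves $\mathcal A$ and $\ell$.

The basic example is $D^b(\mathbb F_2)$, the bounded derived category of finite-dimensional vector spaces.

Let $\mathcal D$ be measured. The category $\operatorname{Fun}(\Pi,\mathcal D)$ has a componentwise t-structure, whose heart consists of the sheaves of Section 3. The functions (1) are defined on all its objects.

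For a face $F$, let $\Phi_FK$ be the total cofibre of the cube $(K_{F'})_{F'\subseteq F}$. For instance, $\Phi_\varnothing K=E$ and $\Phi_{x_i}K=\operatorname{cone}(L_i\to E)$. Define
$$(DK)_F=D(\Phi_{TF}K)[2]. \tag{3}$$
Duality exchanges iterated cofibres and iterated fibres, and these are inverse operations on cubes. Hence $D^2\simeq\mathrm{id}$. The functor $D$ replaces $(e,\lambda,\rho,\eta)$ by
$$\big(e,\ ne-\rho,\ ne-\lambda,\ \eta-(n-1)(\lambda+\rho)+n(n-1)e\big).$$
So it preserves $\chi$ and changes the sign of $\deg$.

If a set $Z$ of faces is a difference of two subcomplexes, let $Z\otimes A$ be the diagram that is constant with value $A$ on $Z$ and zero elsewhere. An *$x$-star* consists of one vertex $x_i$ and some edges at it, without the empty face. We define *$y$-stars* likewise. Let $G[S,S']$ be the subcomplex induced on $\{x_i:i\in S\}\cup\{y_j:j\in S'\}$.

**Proposition 9.** There is a Verdier quotient $\pi:\operatorname{Fun}(\Pi,\mathcal D)\to\mathcal D^+$ that is a measured category, with length induced by $\chi$ and duality induced by (3). It has the following properties, for every $A\in\mathcal A$.

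1. If all components of $K$ lie in $\mathcal D^{\ge0}$, then $\pi K\in(\mathcal D^+)^{\ge0}$.
2. $\pi(Z\otimes A)=0$ if $Z$ is an $x$-star with $a$ edges, a $y$-star with $b$ edges, or $G[S,[n]\setminus S]$ with $|S|=b+1$.
3. $\pi(Z\otimes A)$ lies in the heart if $Z$ is a single edge, an $x$-star with at least $a$ edges, or $G[S,S']$ with $S\cup S'=[n]$, $|S|>b$ and $|S'|>a$.

*Proof.* **Step 1: the first tilt.** The class $\mathcal F$ is closed under subobjects and extensions, and sheaves have finite length. So $\mathcal F$ belongs to a torsion pair $(\mathcal T,\mathcal F)$. Sheaves with $E=0$ lie in $\mathcal T$ and have nonnegative degree.

Let $K\in\mathcal T$, and let $K'$ be maximal among its subsheaves of largest degree. All nonzero subsheaves of $K/K'$ have negative degree. Hence $K/K'$ is torsion-free, lies in $\mathcal F$, and vanishes. Thus $K$ has the largest degree among its subsheaves, and $\deg K\ge0$.

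If $\deg K=0$, the kernel of the map from $K$ to the constant sheaf $E$ has degree $0$, so it is a point sheaf. The image of this map then lies in $\mathcal F$ and vanishes. So $K$ is a point sheaf.

Let $\mathcal B$ be the tilted heart. For $B\in\mathcal B$, write $B^{-1}\in\mathcal F$ and $B^0\in\mathcal T$ for its cohomology sheaves. We have $\deg\ge0$ on $\mathcal B$, and (2) gives
$$\deg B=0\ \Longrightarrow\ \chi(B)\ge0,\text{ with equality only if }B^0=0. \tag{4}$$

**Step 2: the second tilt.** Fix $B\in\mathcal B$, and let $M\subseteq B$ be a subobject in $\mathcal B$ with quotient $C$. Then
$$\chi(M)=\chi(B)-\chi(C^0)+\chi(C^{-1}).$$
The sheaf $C^0$ is a quotient of $B^0$, so $\chi(C^0)$ takes finitely many values. Also $-\deg C^{-1}\le\deg C\le\deg B$, so $\chi(C^{-1})\le a\deg B$ by (2). Hence $\chi$ attains a maximum on the subobjects of $B$.

Choose a maximizer $M$ of largest degree. For any maximizer $M'\supseteq M$, the quotient $M'/M$ has $\deg=\chi=0$. By (4), it is the shift of a subsheaf of $(B/M)^{-1}$. Since that sheaf has finite length, we can enlarge $M$ to a maximizer that is maximal under inclusion.

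All quotients of $M$ now have $\chi\ge0$, and all nonzero subobjects of $B/M$ have $\chi<0$. Therefore
$$\mathcal P=\{B:\chi\ge0\text{ on all quotients}\},\qquad \mathcal N=\{B:\chi<0\text{ on all nonzero subobjects}\}$$
form a torsion pair in $\mathcal B$. Let $\mathcal H$ be the tilted heart. Then $\chi\ge0$ on $\mathcal H$.

Put $h^i(X)=\chi(H^i_{\mathcal H}X)$. These numbers are subadditive in exact triangles. For $B\in\mathcal B$, the only ones that can be nonzero are
$$h^0(B)=\max_{M\subseteq B}\chi(M),\qquad h^1(B)=h^0(B)-\chi(B). \tag{5}$$
By (4), the objects of degree $0$ in $\mathcal B$ lie in $\mathcal P\subseteq\mathcal H$. This includes all point sheaves.

**Step 3: the dual of $\mathcal B$.** We claim that, for $B\in\mathcal B$, the object $DB$ has $\mathcal B$-cohomology only in degrees $-1$ and $0$.

Let $K$ be torsion-free. By (3), $DK$ has two cohomology sheaves: a point sheaf in degree $-1$, and a torsion-free sheaf $K^*$ in degree $-2$. The components of $K^*$ are $DE$, $R_i^\perp$, $L_j^\perp$ and $R_i^\perp\cap L_j^\perp$, where $V^\perp=D(E/V)$. Every sheaf has $\mathcal B$-cohomology in degrees $0$ and $1$. This proves the claim for $B=K[1]$ with $K\in\mathcal F$.

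If $K$ is torsion-free and lies in $\mathcal T$, then $\deg(K^*|V^\perp)=-\deg(K/V)\le0$ for all $V$. So $K^*\in\mathcal F$ and $DK\in\mathcal B[1]$.

The dual of a point sheaf is a point sheaf. The dual of a sheaf supported at one vertex is $K'[1]$, where $K'$ is a sheaf with $E=0$. Every object of $\mathcal B$ is an iterated extension of objects of these four kinds, and the claim follows.

Let $\mathcal B_1=\{B\in\mathcal B:DB\in\mathcal B[1]\}$. By the claim and the long exact sequence, $\mathcal B_1$ is closed under subobjects.

Dualizing the $\mathcal B$-truncation triangle of $DB$ gives a triangle $B_0\to B\to B_1$, with $DB_0\in\mathcal B$ and $DB_1\in\mathcal B[1]$. By the claim, $B_0$ lies in degrees $-1,0$ and $B_1$ lies in degrees $0,1$. The long exact sequence then places both in $\mathcal B$. So every $B\in\mathcal B$ fits into an exact sequence
$$0\to B_0\to B\to B_1\to0,\qquad DB_0\in\mathcal B,\quad B_1\in\mathcal B_1. \tag{6}$$
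Since $D$ changes the sign of the degree, both $B_0$ and $DB_0$ have degree $0$. In particular, (4) shows that $\mathcal N\subseteq\mathcal B_1$.

**Step 4: the dual of $\mathcal H$.** On $\mathcal B_1$ put $B^\dagger=(DB)[-1]$. This is an involution of $\mathcal B_1$ that changes the sign of $\chi$. Let $0\to M\to B\to C\to0$ be the $(\mathcal P,\mathcal N)$-decomposition of some $B\in\mathcal B_1$. All three terms lie in $\mathcal B_1$, so $C^\dagger$ is a subobject of $B^\dagger$. By (5),
$$h^0(B^\dagger)\ge-\chi(C)=h^1(B),\qquad\text{equivalently}\qquad h^1(B^\dagger)\ge h^0(B).$$
Exchanging $B$ and $B^\dagger$ gives equality. Thus $h^i(DB)=h^{-i}(B)$ for $B\in\mathcal B_1$.

By (6), every $X\in\mathcal H$ is an iterated extension of objects of the form $B_0$, objects of $\mathcal P\cap\mathcal B_1$, and objects of $\mathcal N[1]$. The dual of each of these has $h^i=0$ for $i\ne0$. Since $D$ preserves $\chi$, we conclude that
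$$h^i(DX)=0\quad(i\ne0),\qquad h^0(DX)=\chi(X). \tag{7}$$

**Step 5: the quotient.** Call $X$ *null* if all $h^i(X)$ vanish. The null objects form a thick subcategory. Let $\mathcal D^+$ be the quotient by it.

The t-structure with heart $\mathcal H$ descends to $\mathcal D^+$. Only orthogonality needs checking. Consider a roof $X\leftarrow X'\to Y$, with $X$ in degrees $\le0$ and $Y$ in degrees $\ge1$. The map $\tau^{\le0}X'\to X'$ has null cone, and its composite to $Y$ is zero. So the roof represents zero.

The function $\chi$ descends and is positive on nonzero objects of the new heart. By (7), $D$ descends and preserves that heart. So $\mathcal D^+$ is measured. Assertion (1) holds because each tilt enlarges the class of objects in degrees $\ge0$.

**Step 6: stars and induced subcomplexes.** If $|S|=b+1$, the sheaf $G[S,[n]\setminus S]\otimes A$ lies in $\mathcal F$ and has $\deg=\chi=0$. Its shift therefore lies in $\mathcal H$ and is null.

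Let $B=Z\otimes A$ for one of the stars in assertion (2). Then $B\in\mathcal T$ and $\chi(B)=0$, and all subsheaves of $B$ have $\chi\le0$. A subobject $M\subseteq B$ in $\mathcal B$ is a sheaf in $\mathcal T$ with a map to $B$ whose kernel $K$ lies in $\mathcal F$.

Let $\bar M$ be the image of $M$ in the constant sheaf $E=M_\varnothing=K_\varnothing$. It contains $K$, and the two agree at all vertices except the centre of the star. Since $\bar M/V$ is a quotient of $M\in\mathcal T$, we get
$$\deg(K/V)+\ell(E/V)\ge\deg(\bar M/V)\ge0\qquad(V\subseteq E).$$
Lemma 7 with $c=0$ gives $\chi(K)\le0$, and hence $\chi(M)\le0$. By (5), $B$ is null. This proves assertion (2).

Point sheaves lie in $\mathcal H$, and a larger star is an extension of a point sheaf by a null star. Given $G[S,S']$ as in assertion (3), choose $S_0$ of size $b+1$ with $[n]\setminus S'\subseteq S_0\subseteq S$. Start from $G[S_0,[n]\setminus S_0]$. Add the vertices $y_j$ with $j\in S_0\cap S'$, each with its $b$ edges. Then add the vertices $x_i$ with $i\in S\setminus S_0$, each with its $|S'|-1\ge a$ edges. The heart is closed under extensions, so assertion (3) follows. ∎

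## 5 Capacity and Equivariant Maps

Let $\Pi_s$ be the face poset of $G_{n_s}$. Then
$$\mathcal C=\operatorname{Fun}(\Pi_1\times\dots\times\Pi_k,\,D^b(\mathbb F_2))$$
is the bounded derived category of sheaves of finite-dimensional vector spaces on $\Sigma$.

Put $\mathcal D_{k+1}=D^b(\mathbb F_2)$ and $\mathcal D_s=\mathcal D_{s+1}^+$, using the parameters $a_s,b_s$. Applying the quotient functors successively, from the last factor to the first, gives an exact functor
$$Q:\mathcal C\to\mathcal D_1.$$
It commutes with duality, where the duality on $\mathcal C$ is obtained by iterating (3). By Proposition 9(1), it sends sheaves to $\mathcal D_1^{\ge0}$.

We write $\chi$ for the length on $\mathcal D_1$. If $Z$ is a difference of subcomplexes of $\Sigma$, we write $\mathbf 1_Z$ for the sheaf that equals $\mathbb F_2$ on $Z$ and zero elsewhere.

**Definition 10.** The capacity of a subcomplex $X$ is $h(X)=\chi(H^0Q\mathbf 1_X)$.

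For a top face $F$, the object $Q\mathbf 1_{\{F\}}$ lies in the heart and has length $1$, by Proposition 9(3). The long exact sequence now gives Theorem 3(1).

For Theorem 3(2) we must pass from $\mathcal D_1$ back to actual complexes. Say that an exact functor $\Theta$ *lifts* if every morphism $\bar X\to\Theta Y$ is isomorphic, over $\Theta Y$, to the image of a morphism $X\to Y$.

**Lemma 11.** The functor $Q$ lifts. Moreover, if $f:X\to Y$ satisfies $Qf=0$, then there is $t:X'\to X$ with $Qt$ invertible and $ft=0$.

*Proof.* Verdier quotients lift, by the description with roofs, and composites of lifting functors lift. It remains to show that if $\Theta$ lifts, then so does the induced functor on $\Pi$-diagrams. Call a diagram $\bar X$ *good* if every morphism $\bar X\to\Theta Y$ can be lifted.

For a face $F$, let $\bar F$ be its set of subfaces. Morphisms $\bar F\otimes\bar A\to\Theta Y$ are the same as morphisms $\bar A\to\Theta Y_F$. So the diagrams $\bar F\otimes\bar A$ are good. They generate all diagrams under shifts and cofibres, and shifts of good diagrams are good.

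Let $\bar X=\operatorname{cofib}(\bar A\to\bar B)$ with $\bar A,\bar B$ good, and let $\bar X\to\Theta Y$ be given. Lift $\bar B\to\Theta Y$ to $g:B\to Y$. The given nullhomotopy on $\bar A$ defines a map $\bar A\to\Theta\operatorname{fib}(g)$, which we lift to $A\to\operatorname{fib}(g)$. Then $\operatorname{cofib}(A\to B)\to Y$ is the required lift.

For the second assertion, the map $Q\operatorname{fib}(f)\to QX$ has a section. Lift this section to $X'\to\operatorname{fib}(f)$, and compose with the map to $X$. ∎

Put $r=2k$. For a complex $K$ of sheaves, let
$$C_*(K)=\bigoplus_FK_F[\,|F|\,]$$
be the total simplicial chain complex, graded homologically, with the empty face in degree $0$. Let $(TK)_F=K_{TF}$. Tensor products are taken componentwise over $\mathbb F_2$.

Iterating (3) gives
$$(DL)_F=\Big(\bigoplus_{F'\subseteq F}L_{TF'}[\,|F'|\,]\Big)^{\!*}[r].$$
This is a complex of sums of the injective sheaves $\mathbf 1_{\{F:\,F\supseteq F'\}}$, which represent the functors $K\mapsto K_{F'}^*$. Consequently, naturally in $K$,
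$$\operatorname{Hom}_{\mathcal C}(K,(DL)[-i])\cong H_{r-i}\big(C_*(K\otimes TL)\big)^*. \tag{8}$$

Put $M(K)=C_*(K\otimes TK)$. This complex carries an involution, again denoted by $T$, that exchanges $F$ with $TF$ and swaps the tensor factors. Chain maps of $K$ induce equivariant chain maps of $M(K)$. Call $K$ *admissible* if it is a bounded complex of projective sheaves in nonnegative homological degrees.

**Lemma 12.** For every admissible $K$ there are an admissible $K'$ and a chain map $g:K'\to K$ such that $H^0Qg$ is invertible and $M(g)$ is zero on $H_j$ for $0\le j<r$.

*Proof.* Lift $\tau^{\le0}QK\to QK$ to a map $L\to K$. Then $QL\in\mathcal D_1^{\le0}$ and $QDL\in\mathcal D_1^{\ge0}$. So $Q$ kills every morphism $L\to(DL)[-i]$ with $i\ge1$.

Let $f$ be a morphism out of $L$ whose components form bases of the finite-dimensional spaces $\operatorname{Hom}(L,(DL)[-i])$, for $1\le i\le r$. Lemma 11 gives $t:L'\to L$ with $Qt$ invertible and $ft=0$. By (8), the map
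$$C_*(L'\otimes TL)\to C_*(L\otimes TL) \tag{9}$$
is zero on $H_j$ for $0\le j<r$.

Let $K'$ be an admissible resolution of the ordinary truncation $\tau^{\le0}L'$. The cone of $K'\to L'$ is built from sheaves in cohomological degrees $\ge1$, so $Q$ sends it to $\mathcal D_1^{\ge1}$. Hence $K'\to L'$ is an isomorphism on $H^0Q$. Represent the composite $K'\to L'\to L\to K$ by a chain map $g$. On homology, $M(g)$ factors through (9). ∎

*Proof of Theorem 3(2).* Start with a projective resolution $K_0\to\mathbf 1_X$. Apply Lemma 12 repeatedly to obtain $K_r\to\dots\to K_0$.

The map $H^0Q\mathbf 1_X\to H^0Q\mathbf 1_\Sigma$ is injective, because $\mathbf 1_\Sigma/\mathbf 1_X$ is a sheaf. Since $h(X)>0$, the composite $K_r\to\mathbf 1_\Sigma$ is therefore nonzero. All structure maps of $\mathbf 1_\Sigma$ are isomorphisms, so this composite is nonzero at the empty face. Choose $w\in(K_r)_\varnothing$ of degree $0$ that maps to $1$.

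The element $z_0=w\otimes w$ is an invariant cycle of degree $0$ in $M(K_r)$. Its image in $M(K_{r-1})$ is a boundary $\partial z_1$. Then $(1+T)z_1$ is a cycle, and its image in $M(K_{r-2})$ is a boundary $\partial z_2$. Continue in this way, and map all these chains to $M(\mathbf 1_X)$, which is the augmented chain complex of $X\cap TX$. We obtain chains $z_j$ of dimension $j-1$ with
$$\partial z_1=\varnothing,\qquad \partial z_{j+1}=(1+T)z_j\quad(1\le j<r).$$

An equivariant map $X\cap TX\to S^{r-2}$ can be made cellular, for the decomposition of the sphere with two cells in each dimension. By induction on $j$, the displayed relations force the image of $z_j$ to be exactly one of the two cells of dimension $j-1$, for $j\le r-1$. But the image of $z_r$ is zero. This contradicts $\partial z_r=(1+T)z_{r-1}$. ∎

## 6 The Capacity of the Staircase Complex

Call a sheaf *regular* if its image under $Q$ lies in the heart. We use the same word for a set $Z$ of faces if $\mathbf 1_Z$ is regular, and we write $\chi(Z)=\chi(Q\mathbf 1_Z)$. A regular subcomplex $X$ has $h(X)=\chi(X)$.

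Extensions of regular sheaves are regular. So is the quotient of a regular sheaf by a regular subsheaf: its image lies in degrees $\le0$ because it is a cofibre, and in degrees $\ge0$ because it comes from a sheaf.

Applying Proposition 9(3) to $G[[n_s],[n_s]]$ in each factor shows that $\Sigma$ is regular. By (1), the $s$-th factor multiplies $\chi$ by $a_sb_s$. This proves Theorem 3(3).

Now take the parameters of Theorem 3(4). For $C\subseteq[n]$, let $\Lambda_C$ consist of the faces of $\Lambda$ with no $v$-entry in $C$. The case $C=\varnothing$ of the following lemma completes the proof of Theorem 3.

**Lemma 13.** If $c=|C|\le q$, then $\Lambda_C$ is regular and $\chi(\Lambda_C)=(p)_k(q-c)_k$.

*Proof.* We use induction on $k$. For $k=0$ the complex is $\{\varnothing\}$ and the claim is trivial. Let $k\ge1$, and write $a=a_1$ and $b=b_1=q-k+1$.

The last $k-1$ factors carry a staircase complex $\Lambda'$ with parameters $(p-1,q+1)$. By induction, $\Lambda'_S$ is regular for $|S|\le q+1$, with
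$$\chi(\Lambda'_S)=(p-1)_{k-1}(q+1-|S|)_{k-1}. \tag{10}$$
Over a face of the first factor with $v_1\in C$, the complex $\Lambda_C$ has no faces. Over any other face it is $\Lambda'_{C\cup\{i\}}$ if $u_1=i$, and $\Lambda'_C$ if $u_1$ is missing. The value of $\chi(\Lambda_C)$ follows from (1) and (10); see Appendix A. It remains to prove regularity.

*Case 1: $c>b$.* By (10), $\Lambda'_S$ maps to zero in $\mathcal D_2$ whenever $b+2\le|S|\le q+1$. So $Q$ kills the faces with $u_1=i$, for each $i\notin C$. The remaining faces form the join $G[C,[n]\setminus C]*\Lambda'_C$. This is killed by $Q$ as well: by Proposition 9(2) if $c=b+1$, and by (10) if $c\ge b+2$. Hence $Q\mathbf 1_{\Lambda_C}=0$.

*Case 2: $c\le b$.* Choose $J\supseteq C$ with $|J|=q+1=b+k$. For $i\notin J$, the faces with $u_1=i$ form the product of $\Lambda'_{C\cup\{i\}}$ and an $x$-star with $n-1-c\ge a$ edges. This set is regular by Proposition 9(3). It therefore suffices to treat the subcomplex $Y$ in which $u_1$ is missing or belongs to $J$.

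For $C\subseteq S\subseteq J$ and $I\subseteq J\setminus S$, let $Z(S,I)$ be the set of faces of $\Lambda'_S$ whose $v$-entries include every element of $I$. For $j\in J\setminus(S\cup I)$ there is an exact sequence
$$0\to\mathbf 1_{Z(S\cup\{j\},I)}\to\mathbf 1_{Z(S,I)}\to\mathbf 1_{Z(S,I\cup\{j\})}\to0.$$
Since $Z(S,\varnothing)=\Lambda'_S$, induction on $|I|$ shows that all the sets $Z(S,I)$ are regular.

Filter $Y$ by the number of distinct elements of $J$ among $v_2,\dots,v_k$. The successive quotients are direct sums of the sheaves of the sets
$$G[S,[n]\setminus C]\times Z(S,J\setminus S),\qquad C\subseteq S\subseteq J.$$
Such a set is empty unless $|S|\ge|J|-(k-1)=b+1$. Moreover, $S\cup([n]\setminus C)=[n]$ and $n-c>a$. By Proposition 9(3), all these sets are regular. Hence so is $Y$. ∎

## A Evaluating $\chi$ on the Staircase Complex

In the notation of Lemma 13, put
$$w_0=(p-1)_{k-1}(q+1-c)_{k-1},\qquad w_1=(p-1)_{k-1}(q-c)_{k-1}.$$
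By (10), the diagram of $\Lambda_C$ over the first factor has
$$e=w_0,\qquad \lambda=cw_0+(n-c)w_1,\qquad \rho=(n-c)w_0,$$
$$\eta=c(n-c)w_0+(n-c)(n-1-c)w_1.$$
Substituting into (1) and using $a+b=n-1$ gives
$$\chi(\Lambda_C)=(b-c)\big[(n-c)w_1-(b+1-c)w_0\big].$$
Since $b=q-k+1$, we have $(b+1-c)w_0=(q+1-c)w_1$. The bracket therefore equals $pw_1$, and
$$\chi(\Lambda_C)=(q-c-k+1)\,p\,w_1=(p)_k(q-c)_k.\qquad∎$$
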